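# The Berge conjecture for the torus and cable classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greene proved that every integral lens space surgery on a knot $K\subset S^3$ is homologous to a surgery on a Berge knot $B$. The Berge conjecture asserts that $K=B$. We prove this whenever $B$ is not hyperbolic, which covers a density-one set of Berge's classes. It follows that the Alexander polynomial detects torus knots among knots with lens space surgeries, and that the Goda–Teragaito conjecture holds. The proofs use pseudoholomorphic spheres in closed symplectic 4-manifolds built from the surgery.

## 1. Introduction

Let $K\subset S^3$ be a knot of genus $g$, and let $p$ be a positive integer. Write $K_p$ for the result of $p$-surgery and $K^*\subset K_p$ for the core of the surgery solid torus. The meridian $\mu_K$ generates $H_1(K_p)=\mathbb Z/p$, and $[K^*]=\pm\mu_K$. Call two surgeries $(K,p)$ and $(B,p)$ **homologous** if some orientation-preserving diffeomorphism $K_p\to B_p$ takes $\mu_K$ to $\pm\mu_B$.

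The Berge conjecture says that every integral lens space surgery comes from Berge's construction [Be]. Greene proved that every such surgery $(K,p)$ is homologous to a Berge surgery $(B,p)$ [Gr, Theorem 1.2]. The dual $B^*$ is a simple knot, and each homology class in a lens space contains exactly one simple knot. So $B$ is unique, and the conjecture asserts that $K=B$.

**Previous results.** This assertion was known in the following classes:

- $B$ is the unknot (Kronheimer–Mrowka–Ozsváth–Szabó [KMOS]);
- $p\ge 4g-1$ (Baker [Ba]; see also [Ra]);
- $(B,p)=(T_{3,5},14)$ or $(T_{3,7},22)$ (Guo [Guo], who thereby proved the Bleiler–Litherland conjecture);
- $g\le5$ (Schmalian–Sivek [SS]).

Baker, Kegel and McCoy showed that $p\le 3g+4$ unless $B$ is the unknot or $T_{2,2g+1}$ (see [SS, §1]). So apart from those knots, the list covers only finitely many classes. The conjecture is also known if $K$ itself is assumed to be non-hyperbolic [Mo, BL, Wu] or to have tunnel number one [LMP].

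The positive integral lens space surgeries on nontrivial non-hyperbolic knots are Berge's types I and II. For coprime $a,b\ge2$, they are

- the torus knot $T_{a,b}$, with $p=ab\pm1$;
- the $(2,2ab\pm1)$-cable of $T_{a,b}$, with $p=4ab\pm1$.

**Theorem A.** *Let $(B,p)$ be a lens space surgery on a non-hyperbolic knot. If $(K,p)$ is homologous to $(B,p)$, then $K=B$.*

The method also applies to Seifert fibered surgeries.

**Theorem B.** *If $p>ab$ and $(K,p)$ is homologous to $(T_{a,b},p)$, then $K=T_{a,b}$.*

**Corollary 1.** *The Berge conjecture holds in all but a proportion $O(1/\log N)$ of the Berge classes with $p\le N$.*

**Corollary 2.** *A knot that has a lens space surgery and the Alexander polynomial of $T_{a,b}$ is $T_{a,b}$ or its mirror.*

**Corollary 3** (the Goda–Teragaito conjecture [GT]). *If $K$ is hyperbolic and $K_p$ is a lens space, then $K$ is fibered and $2g+8\le p\le 4g-1$.*

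**Corollary 4.** *Let $p=ab-1$ or $p>ab$. If $p$ is an odd prime power or twice one, then $p$ is a characterizing slope for $T_{a,b}$.*

Corollary 4 contains the three characterizing slopes found in [Guo]. For general torus knots, integer slopes were known to be characterizing when $p\ge\frac{43}{4}(ab-a-b)$ [McC].

We do not prove the Berge conjecture in the classes of hyperbolic Berge knots.

**Method.** Hedden and Plamenevskaya [HP] showed that $K^*$ supports tight contact structures on both orientations of the lens space, and proposed using them to study the Berge conjecture. These structures were studied further by Cornwell [Co] and Mark–Tosun [MT]. We fill them by manifolds containing chains of holomorphic spheres, and close up with symplectic surgery cobordisms in the style of Gay [Ga].

In a torus class, an exceptional sphere gives a ribbon concordance from $T_{a,b}^*$ to $K^*$, and an argument of Gordon [Go] finishes the proof. In a cable class, a circle of spheres gives a commutation relation that is impossible in a hyperbolic knot group.

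## 2. Quoted results

The letter $\sigma$ denotes a sign, identified with $\pm1$. Contact structures are cooriented.

**(Q1)** If $K_p$ is an L-space, then $K$ is fibered and supports the standard contact structure on $S^3$ [OS1, N1, He]. For $|i|\le p/2$ one has $d(K_p,i)=d(\mathrm{unknot}_p,i)-2t_i(K)$, where the torsion coefficient $t_i(K)$ vanishes exactly when $|i|\ge g$ [OS1, OS2].

**(Q2)** In this situation, the rational open book with binding $K^*$ supports a contact structure $\xi_\sigma$ on $\sigma K_p$, unique up to isotopy [BEV]. The structure $\xi_+$ is tight if $p\ge2g$. Both $\xi_+$ and $\xi_-$ are tight if $K_p$ is a lens space [HP].

**(Q3)** On a lens space, or on a small Seifert L-space with $e_0=-2$, tight contact structures inducing the same $\mathrm{Spin}^c$ structure are isotopic [Ho; Gh, Theorem 1.3].

**(Q4)** Suppose $K$ is hyperbolic and $K_p$ is a lens space. Then the pseudo-Anosov monodromy has no interior fixed points [N2, GS]. Its degeneracy slope is an integer $n$ with $|n-p|\le1$ (see [Guo, Proposition 2.8] or [SS, Lemma 3.4]).

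**(Q5)** Let $(Z,\omega)$ be a closed symplectic 4-manifold with $b_1=0$ and $b^+=1$. Let $A\neq0$ satisfy $A^2+c_1(A)\ge0$ and $\omega(A)+c_1\cdot[\omega]>0$. Then, for every compatible $J$, the class $A$ is a positive integer combination of irreducible $J$-curves [Ta, LL].

Indeed, by wall crossing, one of $A$ and $-\mathrm{PD}(c_1)-A$ has nonzero Gromov–Taubes invariant, and the latter has negative area.

**(Q6)** Suppose that a closed symplectic 4-manifold with $b_1=0$ contains a symplectic sphere $S$ of square zero. Then it is a blow-up of an $S^2$-bundle over $S^2$ with fiber $S$ [Mc]. Consequently, any class $A$ with
$$A\cdot S=1,\qquad A^2=c_1(A)-2\in\{-1,0\}$$
contains an embedded symplectic sphere. For every compatible $J$, it contains a genus-zero stable curve through any $A^2+1$ given points.

To see this, note that the adjunction equality forces $A$ to pair to $0$ and $1$ with the two components of each singular fiber. Blowing down the components of the first kind turns $A$ into a standard section class of a minimal ruled surface.

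**(Q7) Neck stretching** [BEHWZ]. Let $Y\subset(Z,\omega)$ be a contact-type rational homology sphere, with nondegenerate contact form $\alpha$ and collar $([0,\eta]\times Y,d(e^r\alpha))$. Call the side into which the Liouville field points *outer*. Let $J_n$ be compatible structures, fixed outside the collar, that make the collar a cylindrical neck $[-n,n]\times Y$.

Any sequence of genus-zero stable $J_n$-curves in a fixed class $A$ has a subsequence converging to a holomorphic building. In particular, for any prescribed accuracy, the following holds for $\tau$ outside a bounded number of intervals of bounded length. The curves meet $\{\tau\}\times Y$ transversally in a possibly empty union of circles, which are $C^1$-close to closed Reeb orbits.

Write $A=A_{\rm in}+A_{\rm out}$ in rational homology. These orbits satisfy
$$\text{total action}\le\omega(A_{\rm out}).\tag{1}$$
Indeed, by Stokes' theorem, the area of the outer part of the curve plus the integral of $e^r\alpha$ over the circles equals $\omega(A_{\rm out})$.

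We also need an elementary fact.

**Lemma 2.1.** *Let $L,L'$ be oriented lens spaces of order $p>2$, with generators $m,m'$ of $H_1$ having equal self-linking. Suppose the cores of the Heegaard solid tori represent $\pm im,\pm jm$ in $L$ and $\pm im',\pm jm'$ in $L'$. Then an orientation-preserving diffeomorphism $L\to L'$ takes $m$ to $m'$.*

*Proof.* Ignoring orientations, both marked manifolds are the quotient of $S^3$ by $\mathrm{diag}(\zeta^{i'},\zeta^{j'})$. Here $\zeta=e^{2\pi\sqrt{-1}/p}$ and $ii'\equiv jj'\equiv1 \pmod p$. The resulting diffeomorphism preserves a self-linking number of order $p>2$, so it preserves orientation. ∎

## 3. Symplectic surgery cobordisms

In this section $K$ is nontrivial and $K_p$ is an L-space. Let $M$ be the exterior of $K$, with fibration $t:M\to\mathbb R/\mathbb Z$ and fiber $F$. Choose collar coordinates $(r,t,\phi)$ with $\partial M=\{r=1\}$, so that $\partial_t$ is the meridian and $\partial_\phi$ is the oriented boundary of $F$.

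Call a 1-form $\beta$ on $M$ **$\theta$-adapted** if $d\beta$ is positive on the fibers and $\beta=r(d\phi-\theta\,dt)$ on the collar. Such forms exist for every $\theta$. To construct one, suspend an area-preserving monodromy of total area $1$ whose flow near $\partial M$ is $\partial_t+\theta\partial_\phi$. The resulting closed 2-form is exact because $H^2(M)=0$. By Stokes' theorem on $F$, a primitive has the required collar form up to terms $c\,dt+df$, which we subtract.

A **characteristic** is a closed leaf of $\ker d\beta$, possibly multiply covered. Its **degree** is its linking number with $K$. A loop is **peripheral** if it is freely homotopic into $\partial M$.

**Lemma 3.1.** *Let $K$ be hyperbolic, let $K_p$ be a lens space, and let $0<\theta\le 1/(p-1)$. There is a $\theta$-adapted form with no characteristic of degree $1$ and no peripheral characteristic of degree less than $p-1$.*

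*Proof.* Collapse $\partial F$ to a point $o$. The pseudo-Anosov monodromy $\psi$ preserves the area form defined by its transverse measures. Near a $k$-pronged singularity, or near $o$, use symplectic polar coordinates $(\varrho,\vartheta)$. There $\psi$ is a rotation composed with the time-one map of a constant multiple of the Hamiltonian $\varrho\sin k\vartheta$.

Cut these Hamiltonians off near $\varrho=0$ (compare [CC]). This gives a smooth area-preserving map arbitrarily $C^0$-close to $\psi$.

By (Q4), the rotation at $o$ has order $n\ge p-1$. The cut-off flow preserves the sectors bounded by the rays $\sin k\vartheta=0$. So every periodic orbit that stays near $o$, other than $o$ itself, has period divisible by $n$.

Very near $o$ the map is a rigid rotation, with suspension $\partial_t+\frac1n\partial_\phi$. Remove a small invariant disc, and change the rotation number monotonically from $1/n$ to $\theta$ in a collar of its boundary. All periods in this collar are at least $p-1$.

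If the cutoffs are small, compactness shows that every orbit of period less than $p-1$ is close to a periodic orbit of $\psi$. We have just seen that this orbit of $\psi$ is not $o$. So the period is not $1$, by (Q4). The suspended orbit is freely homotopic to an interior closed orbit of the pseudo-Anosov flow, and such orbits are never peripheral [JG]. ∎

### The construction

Fix a $\theta$-adapted $\beta$ and extend it over an infinite end $r\ge1$, obtaining $\widehat M$. For small $\delta>0$, give $\mathbb R_s\times\widehat M$ the symplectic form
$$\omega=ds\wedge dt+\delta\,d\beta .$$
On the end, put $y=\delta r$ and $x=s-\theta y$. There $\omega=dx\wedge dt+dy\wedge d\phi$ is toric, with moment map $(x,y)$. Set
$$x_+=\tfrac1{100},\quad x_0=0,\quad x_-=1,\qquad \Pi=\{x\ge0,\ y\ge\delta,\ px_+\le px+y\le px_-\}.$$
For $j\in\{+,0,-\}$, let *edge $j$* be the edge of $\Pi$ whose line passes through $(x_j,0)$.

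Choose $x_+<s_+<s_0<s_-<x_-$ and disjoint arcs $\gamma_j\subset\Pi$ with the following properties:

- $\gamma_j$ is a smooth graph $x=x(y)$ that starts at $y=\delta$ along the line $s=s_j$;
- $\gamma_j$ ends in the interior of edge $j$;
- $\gamma_j$ is transverse to the rays from $(x_j,0)$.

Take the union of $[s_+,s_-]\times M$ with the preimage of the region between $\gamma_+$ and $\gamma_-$. Perform symplectic cuts along the three edges. This collapses the meridian over edge $0$, and the slope $p\partial_t+\partial_\phi$ over edges $\pm$. The two vertices $(0,px_\pm)$ give smooth points.

Call the result $W$. The preimage $S$ of edge $0$ is a symplectic sphere. It has square zero because the two adjacent edges are parallel.

Let $Y_j$ be the union of $\{s_j\}\times M$ and the preimage of $\gamma_j$. The primitive
$$\alpha_j=(s-x_j)\,dt+\delta\beta$$
equals $(x-x_j)dt+y\,d\phi$ on the toric part. It vanishes on the circles collapsed over edge $j$, so it is smooth near $Y_j$.

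For small $\delta$, the form $\alpha_j$ restricts to a contact form on $Y_j$. Over $\gamma_j$, the Reeb field is the torus direction normal to $\gamma_j$. The closed orbits have the following actions.

- A characteristic of degree $d$ has action $d\,(|s_j-x_j|+O(\delta))$.
- An orbit over $(x,y)\in\gamma_j$ in the class $k\partial_t+l\partial_\phi$ has action $k(x-x_j)+ly$.

The circle over the end of $\gamma_j$ is a Reeb orbit, and it is nondegenerate if the final slope of $\gamma_j$ is irrational. Elsewhere $d\alpha_j$ is positive on the pages $t=\text{const}$, and $\alpha_j(\partial_\phi)>0$. Thus $Y_0$ is the standard contact $S^3$, with binding $K$. Likewise $Y_\sigma=(\sigma K_p,\xi_\sigma)$, with binding $K^*$. Both $Y_\sigma$ are concave boundary components of $W$.

Let $W_\sigma$ be the part of $W$ between $Y_0$ and $Y_\sigma$. It is the union of $M\times I$ and a 4-ball around a vertex, so it is the surgery cobordism. Capping $Y_0$ with a ball gives $\widehat W_\sigma$, the trace of $p$-surgery with its orientation multiplied by $-\sigma$. The boundary $Y_0$ is convex for $W_+$ and concave for $W_-$.

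**Lemma 3.2.** *There are generators $\Sigma_\sigma$ of $H_2(W_\sigma)$ with $[S]=\Sigma_--\Sigma_+$ and*
$$\Sigma_\sigma^2=-\sigma p,\qquad \omega(\Sigma_\sigma)=px_\sigma,\qquad c_1(\Sigma_\sigma)=p+1-\sigma-2g .\tag{2}$$

*Proof.* Take a fiber $F$, and cap it with the disc swept out by $\phi$-circles over a path to the vertex $(0,px_\sigma)$. This surface is a generator and has area $px_\sigma$. Running the two paths along edge $0$ shows that $[S]=\Sigma_--\Sigma_+$.

To compute $c_1$, trivialize $\det TW$ over the interior of $\Pi$ by $\partial_t\wedge\partial_\phi$. The fiber contributes $\chi(F)=1-2g$.

At the vertex there are complex coordinates $z_1,z_2$ with angles $t-p\phi$ and $\sigma\phi$. In these coordinates the trivialization is a multiple of $z_1z_2\,\partial_{z_1}\wedge\partial_{z_2}$, which winds $\sigma-p$ times along a $\phi$-circle. The cap is bounded by this circle reversed, so it contributes $p-\sigma$. ∎

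### Gluing

Let $X$ be a negative definite plumbing of spheres along a tree. Suppose that $H_2(X)=\Sigma^\perp$ in a unimodular lattice $\mathbb L$, where $\Sigma$ is primitive and $\Sigma^2=-\sigma p$. The composite
$$\partial:\mathbb L\to H_2(X)^*\to H_1(\partial X)$$
has the form $A\mapsto(A\cdot\Sigma)\,m$, where $m$ generates $H_1(\partial X)\cong\mathbb Z/p$. The self-linking of $m$ is determined by $\Sigma^2$, and equals that of $\mu_K$ in $\sigma K_p$.

**Lemma 3.3.** *Suppose an orientation-preserving diffeomorphism $f:\sigma K_p\to\partial X$ takes $\mu_K$ to $\pm m$. Then $f$ can be chosen so that the following hold.*

1. *There is an isometry $H_2(X\cup_f\widehat W_\sigma)\cong\mathbb L$ that is the identity on $H_2(X)$ and takes $\Sigma_\sigma$ to $\Sigma$.*
2. *Let $c$ be a characteristic covector of $\mathbb L$ with $c(\Sigma)=p+1-\sigma-2g$. Then $f_*\xi_\sigma$ induces the restriction of the $\mathrm{Spin}^c$ structure on $X$ with Chern class $c|_X$.*

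*Proof.* Each of the two lattices consists of the pairs in $H_2(X)^*\oplus(\mathbb Z\Sigma)^*$ whose images in $\mathbb Z/p$ match. The two matchings agree up to sign. We correct the sign, if necessary, using the involution of $X$ that reverses every sphere. This proves (1).

The class $c$ now defines a $\mathrm{Spin}^c$ structure on the simply connected manifold $X\cup_f\widehat W_\sigma$. By Lemma 3.2, its restriction to the simply connected manifold $W_\sigma$ is the canonical one. That structure restricts to the $\mathrm{Spin}^c$ structure of $\xi_\sigma$. ∎

**Lemma 3.4.** *If $(K,p)$ is homologous to an L-space surgery $(B,p)$ with $2g(B)\le p$, then $g(K)=g(B)$.*

*Proof.* Glue the two traces. As in Lemma 3.3, the resulting lattice is that of the double of the trace of $B$, up to the sign of one generator. Comparing characteristic covectors shows that the diffeomorphism preserves the standard $\mathrm{Spin}^c$ labels up to sign. By (Q1), $t_i(K)=t_i(B)$ for $|i|\le p/2$. Hence the genera agree. ∎

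## 4. A model surface

Compactify $\mathbb C^2$, with weights $a,b$, to $\mathbb P(1,a,b)$. Minimally resolve its two singular points, and take the minimal embedded resolution of $z_1^b=z_2^a$ at the origin. The result is a smooth toric surface $R$, ruled by $z_1^b/z_2^a$. Let $\ell$ be the fiber class. We use the following standard description of $R$.

The curves over the origin form a chain $D_+$, and the curves at infinity form a chain $D_-$:
$$D_\sigma=(C'_\sigma,\ e_\sigma,\ C''_\sigma).$$
Here $e_\sigma$ is a section of square $-1$. The subchains $C'_\sigma$ and $C''_\sigma$ are nonempty and consist of fiber components of square at most $-2$.

The strict transform $U$ of $\{z_1=0\}$ joins the far ends of $C'_+$ and $C'_-$. The strict transform $V$ of $\{z_2=0\}$ joins the far ends of $C''_+$ and $C''_-$. Both are fiber components.

The unit sphere of $\mathbb C^2$ splits $R$ into regular neighborhoods of $D_+$ and $D_-$. It meets each smooth fiber in $T_{a,b}$. So $H_2(R)=\mathbb M_+\oplus\mathbb M_-$, where $\mathbb M_\sigma$ is the unimodular lattice with basis $D_\sigma$.

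Write $\ell=\ell_++\ell_-$ accordingly. The class $\ell_\sigma$ is the dual basis vector to $e_\sigma$, and $\ell_-$ is the class of the curve $z_1^b-z_2^a=1$. Hence
$$\ell_\sigma^2=-\sigma ab,\quad c_1(\ell_\sigma)=1-\sigma(a+b),\quad U\cdot\ell_\sigma=-\sigma a,\quad V\cdot\ell_\sigma=-\sigma b.\tag{3}$$

## 5. Torus classes

Write $T=T_{a,b}$, and let $M_T$ be its exterior.

**Proposition 5.1.** *Let $(K,p)$ be homologous to $(T,p)$. Assume either that $p>ab$, or that $p=ab-1$ and $K$ is hyperbolic. Then $M\cong M_T$.*

*Proof.* Let $\sigma$ be the sign of $p-ab$. The manifold $T_p$ is an L-space, so Lemma 3.4 gives $2g=(a-1)(b-1)$.

**Step 1: the filling.** Fix a smooth fiber of $R$. Blow up $|p-ab|$ times, each time at the point where its strict transform meets the total transform of $D_\sigma$.

Write the final total transform as $C\cup E$, where $E$ is the last exceptional curve. Let $\mathbb L$ be the lattice spanned by its components. The tree $C$ is negative definite, and its components satisfy $C_i^2\le-2$, so $c_1(C_i)\le0$. The curve $E$ meets $C$ once, on a component $C_0$.

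Let $\varepsilon_i$ be the new exceptional classes, and put $\Sigma=-\sigma(\ell_\sigma-\sum\varepsilon_i)$. By (3),
$$\Sigma\cdot C_i=0,\quad \Sigma\cdot E=-\sigma,\quad \Sigma^2=-\sigma p,\quad c_1(\Sigma)=p+1-\sigma-2g .$$

Let $X$ be a regular neighborhood of $C$. A neighborhood of $C\cup E$ is obtained from $X$ by adding one 2-handle, whose cocore lies in the chosen fiber and is bounded by $T$. Therefore
$$(\partial X,\ E\cap\partial X)\cong(\sigma T_p,\ T^*).$$
This boundary is a lens space or a small Seifert L-space with $e_0=-2$.

Contract $C$ to a normal singularity, embedded at the origin of some $\mathbb C^N$. Let $\rho$ be the pullback of $|z|^2$. We may take $X=\{\rho\le r_0\}$, with $r_0$ so small that $\rho$ has no critical points in $X\setminus C$.

Give $X$ a Kähler form equal to $-dd^c\rho$ near the boundary. To get one, add to $-dd^c\rho$ a small multiple of a compactly supported curvature form of a relatively ample divisor supported on $C$.

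By Lemma 3.3, (Q2) and (Q3), $X$ is a strong filling of $Y_\sigma$. Moreover $H_2(X\cup\widehat W_\sigma)=\mathbb L$, with the same first Chern class as in the model.

**Step 2: the contact form.** We arrange the following property of $Y_\sigma$.

> $(\ast)$ The simple orbit $K^*$ is nondegenerate and has action greater than $x_\sigma/2$. Every other closed orbit has action greater than $x_\sigma$.

If $\sigma=+$, take $\theta=0$ and $s_+=3x_+$. Let $\gamma_+$ be the graph of a concave function ending at $x=x_+/4$ with irrational slope. Then $K^*$ has action $3x_+/4$. By concavity, the other simple orbits over $\gamma_+$ have action at least $2x_+$. The characteristics have action at least $2x_+-O(\delta)$.

If $\sigma=-$, take $\beta$ from Lemma 3.1 with $\theta>0$ very small and irrational. Let $\gamma_-$ be the straight line $s=1/4$. The only simple orbit over $\gamma_-$ is $K^*$, with action at least $3/4$. Every characteristic has degree at least $2$, hence action at least $3/2-O(\delta)$.

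A small perturbation of $Y_\sigma$ makes all orbits nondegenerate while preserving $K^*$ and $(\ast)$.

**Step 3: the closed manifold.** Scale $X$ down, and glue it to $W_\sigma$ through a piece of the symplectization of $Y_\sigma$. Then close up along $Y_0$.

- If $\sigma=-$, glue in a star-shaped ball.
- If $\sigma=+$, glue in the complement of a star-shaped ball in a large $\mathbb{CP}^2$. This piece contains a line $H$.

The resulting $(Z,\omega)$ has $b_1=0$ and $b^+=1$. We can arrange that $\omega(E)+c_1\cdot[\omega]>0$. For $\sigma=+$, take $\omega(H)$ large. For $\sigma=-$, this quantity tends to $1+c_1(\Sigma)>0$ as $X$ shrinks.

Extend $\rho$ to a function $h$ on the union of $X$, the symplectization piece and the collar $[0,\eta]\times Y_\sigma$. Require that $h$ increase strictly along the Liouville field, and that its levels in the collar be $\{r\}\times Y_\sigma$.

Choose compatible structures $J_n$ that stretch this collar and have the following properties:

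- they equal the complex structure on $X$;
- they preserve the contact planes on the remaining levels of $h$;
- they make $H$ holomorphic if $\sigma=+$.

Then every level of $h$ other than $C$ is strictly $J_n$-convex.

**Step 4: the class $E$ contains an embedded $J_n$-sphere.** By (Q5), $E$ is a positive combination of irreducible curves. If $\sigma=+$, each of them pairs nonnegatively with $H$, while $E\cdot H=0$. So in both cases all of them lie in $\mathbb L$.

Let $A$ be one that is not a component of $C$. Write
$$A=\tfrac dp\Sigma+\sum q_iC_i,\qquad d=-\sigma A\cdot\Sigma\in\mathbb Z .$$
We have $A\cdot C_i\ge0$ for all $i$, and the inverse of the intersection matrix of $C$ has nonpositive entries. Hence all $q_i\le0$. So $0<\omega(A)\le dx_\sigma$, and $d\ge1$.

The class $E$ itself has $d=1$. Therefore $E=A+D$, with $A$ irreducible and $D\ge0$ supported on $C$. The adjunction inequality gives
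$$0\le A^2-c_1(A)+2=-2E\cdot D+D^2+c_1(D).$$
Each term on the right is nonpositive, and $D^2<0$ unless $D=0$. So $D=0$, and $A$ is an embedded sphere $E_n$. It meets $C$ transversally in a single point, which lies only on $C_0$.

**Step 5: a ribbon concordance.** The sphere $E_n$ meets every level of the neck, since it meets $C$ and $E\notin H_2(X)$. Also $\omega(E_{\rm out})=\omega(\Sigma)/p=x_\sigma$.

By (Q7) and $(\ast)$, for large $n$ some level of the neck meets $E_n$ transversally in one circle, which is $C^1$-close to $K^*$. Fix such an $n$ and such a level.

For small $r_1$, the level $\{\rho=r_1\}$ meets $E_n$ in the link of a smooth germ transverse to $C_0$. The type of this link is determined by the resolution graph with an arrow at $C_0$. So it is $T^*$.

The part of the sphere $E_n$ between these two levels is an annulus from $T^*$ to $K^*$ in a product $Y_\sigma\times I$. Perturb $h$ slightly so that it is Morse on this annulus. Its levels remain strictly $J_n$-convex, so it has no local maxima there.

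**Step 6: Gordon's argument** (compare [Go]). Let $Q$ be the exterior of the annulus. By excision, the inclusions of $M_T$ and $M$ in $Q$ are homology isomorphisms. Since there are no maxima, $Q$ is built from $M_T$ by attaching 1-handles and an equal number of 2-handles. Dually, it is built from $M$ by attaching 2- and 3-handles.

Pass to infinite cyclic covers. The groups $\Phi=\pi_1\widetilde M$ and $\Phi_T=\pi_1\widetilde M_T$ are free of rank $2g$, and $\Phi$ surjects onto $G=\pi_1\widetilde Q$.

The chain complex of $(\widetilde Q,\widetilde M_T)$ is a square matrix over $\mathbb Z[t^{\pm1}]$. Its determinant is $\pm1$ at $t=1$, so it is injective. Hence $H_2(\widetilde Q)=0$, and $H_1(\widetilde M_T)=\mathbb Z^{2g}$ injects into $H_1(G)$.

It follows that $H_2(G)=0$ and that the surjection $H_1(\Phi)\to H_1(G)$ is an isomorphism. By Stallings' theorem [St], $\Phi\to G$ induces isomorphisms on all nilpotent quotients. Free groups are residually nilpotent, so $\Phi\cong G$. Thus $\pi_1M\cong\pi_1Q$.

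The image of $\Phi_T$ in $G$ is free, and it has rank $2g$ by injectivity on $H_1$. Finitely generated free groups are Hopfian, so $\Phi_T\to G$ is injective.

Since $M$ is aspherical, we obtain a $\pi_1$-injective map $M_T\to M$ that restricts to a homeomorphism of boundaries. By Waldhausen [Wa, Theorem 6.1], it is homotopic rel boundary to a covering. This covering has degree one. ∎

If $p>ab$, Proposition 5.1 shows that $K$ is $T$ or its mirror. The mirror has no positive L-space surgery. This proves **Theorem B**.

If $p=ab-1$, the proposition shows that $K$ is not hyperbolic.

## 6. Cable classes

Let $\epsilon=\pm1$ and $p=4ab+\epsilon\ge23$. Let $B$ be the $(2,2ab+\epsilon)$-cable of $T_{a,b}$.

**Proposition 6.1.** *If $(K,p)$ is homologous to $(B,p)$, then $K$ is not hyperbolic.*

*Proof.* Suppose that $K$ is hyperbolic. Lemma 3.4 and the genus formula for cables give $2g=p+1-2a-2b$.

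The lens space $B_p$ is the result of $p/4$-surgery on $T_{a,b}$. Its Heegaard cores are the two exceptional fibers of the torus knot exterior. So the cores of $K_p$ represent $\pm2a\mu_K$ and $\pm2b\mu_K$.

**Step 1: two lattices.** In $R$, write $e=e_\epsilon$ and $e^*=e_{-\epsilon}$. Let $u\subset C'_{-\epsilon}$ and $v\subset C''_{-\epsilon}$ be the neighbors of $e^*$. Adjoin orthogonal classes $f_0,f_1,f_2$ with $f_i^2=-1$ and $c_1(f_i)=1$, and put
$$\mathbb L_\epsilon=\mathbb M_\epsilon\oplus\langle f_0\rangle,\qquad \mathbb L_{-\epsilon}=\mathbb M_{-\epsilon}\oplus\langle f_1,f_2\rangle,\qquad \mathsf S=e^*+2\ell-f_0-f_1-f_2 .$$
Then
$$\mathsf S^2=0,\quad c_1(\mathsf S)=2,\quad \mathsf S\cdot\ell=\mathsf S\cdot f_i=1,\quad \mathsf S\cdot U=\mathsf S\cdot V=0 .$$

Let $\mathsf S_\sigma$ be the component of $\mathsf S$ in $\mathbb L_\sigma$. Since $\mathsf S_\epsilon=2\ell_\epsilon-f_0$, these identities and (3) give
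$$\mathsf S_\sigma^2=-\sigma p,\qquad c_1(\mathsf S_\sigma)=1-2\sigma(a+b),\qquad U\cdot\mathsf S_\sigma=\pm2a,\qquad V\cdot\mathsf S_\sigma=\pm2b,$$
and
$$\ell_+\cdot\mathsf S=-\tfrac{p-1}2,\qquad \ell_-\cdot\mathsf S=\tfrac{p+1}2.\tag{4}$$
In particular, $-\sigma\mathsf S_\sigma$ has the square and the Chern number listed in (2).

Let $G'$ be the chain $C'_{-\epsilon}$ with $u$ replaced by $u-f_1$. Let $G''$ be $C''_{-\epsilon}$ with $v$ replaced by $v-f_2$. Consider the lists
$$(C'_\epsilon,\ \ e-2f_0,\ \ C''_\epsilon)\subset\mathbb L_\epsilon,\qquad (G',\ \ e^*-f_2,\ \ f_1-e^*,\ \ -G'')\subset\mathbb L_{-\epsilon}.$$
Here $-G''$ means that every class in $G''$ is negated.

Direct computation shows that each list is a linear chain. Consecutive classes pair to $1$, other distinct classes pair to $0$, and all squares are at most $-2$. Each list is orthogonal to $\mathsf S$. The first becomes a basis of $\mathbb L_\epsilon$ on adding $f_0$, and the second becomes a basis of $\mathbb L_{-\epsilon}$ on adding $f_1$. So the lists are bases of $\mathsf S_\sigma^\perp\subset\mathbb L_\sigma$. Let $X_\sigma$ be the corresponding linear plumbings.

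The class $U$ pairs to $\pm1$ with the first vertex of each chain, and to $0$ with the other vertices. The class $V$ does the same with the last vertex. So, in the notation of Lemma 3.3, the Heegaard cores of $\partial X_\sigma$ represent $\pm2am$ and $\pm2bm$. By Lemma 2.1, Lemma 3.3 applies for both signs, with $\Sigma=-\sigma\mathsf S_\sigma$.

**Step 2: two fillings.** Every vertex $w$ of either chain satisfies $|c_1(w)|\le-w^2-2$. So Legendrian surgery on a chain of unknots gives $X_\sigma$ a Stein structure with Chern class $c_1$. By Lemma 3.3, (Q2) and (Q3), it fills $Y_\sigma$.

Call $C'_\epsilon,C''_\epsilon,G',G''$ the **end chains**. Their classes satisfy the adjunction equality $c_1(w)=w^2+2$. By (Q3), the Stein plumbing on an end chain has the same contact boundary as the minimal resolution of the corresponding cyclic quotient singularity.

The manifold $X_\sigma$ is obtained from two such Stein plumbings by attaching a Weinstein 1-handle and one or two Weinstein 2-handles. Replace the two plumbings by the resolutions, and reattach the handles. This gives a strong filling with the same topology and Chern class, in which the end chains are configurations of complex spheres.

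Scale these fillings down and form
$$Z=X_+\cup W\cup X_- .$$
Then $H_2(Z)=\mathbb L_+\oplus\mathbb L_-$, with the given $c_1$. The sphere $S$ has class $\mathsf S$. The hypersurface $Y_0=S^3$ has $\mathbb L_+$ on its inner side and $\mathbb L_-$ on its outer side. If $X_-$ is small, (2) and (4) give
$$\omega(\ell_-)\approx\tfrac{p+1}2,\qquad \omega(f_i)\approx1\quad\text{for }f_i\in\mathbb L_- .$$

In constructing $W$, take $\beta$ from Lemma 3.1, with $\theta\in(\frac1p,\frac1{p-1})$ irrational. Let $\gamma_0$ be the straight line $s=3/4$. The only simple orbit over $\gamma_0$ is $K$, whose action exceeds $\frac34(p-1)$. A characteristic of degree $d$ has action about $\frac34d$.

Perturb $Y_0$ slightly to make it nondegenerate, keeping $K$ as an orbit. Since $\frac34(p-1)>\frac{p+1}2$, we obtain the following.

> $(\ast\ast)$ Every closed orbit on $Y_0$ has action greater than $5/4$. Every orbit of action at most $\omega(\ell_-)$ misses $K$, links $K$ at least twice, and is not peripheral.

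Choose compatible structures $J_n$ that stretch along $Y_0$ and make $S$ and the end chains holomorphic. In the neck, $S$ is $[-n,n]\times K$. Take the structure outside the neck to be generic, for all $n$, subject to these conditions. Then every simple $J_n$-sphere outside the end chains has $c_1\ge1$. By adjunction, it is either an exceptional sphere or has nonnegative square.

**Step 3: the curves.** By (Q6), each $f_i$ is represented by a stable $J_n$-curve $\mathcal F_i$. For these classes, the bound in (1) is $0$ or about $1$, which is less than the action of any orbit. A closed curve cannot lie inside the neck. So for large $n$, the curve $\mathcal F_i$ misses $[-n/2,n/2]\times S^3$. It lies on the side determined by its homology class.

Statement (Q6) also applies to $\ell$. The class $\ell$ pairs nonnegatively with every simple $J_n$-sphere:

- it is orthogonal to the end chains;
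- it pairs nonnegatively with exceptional classes, by positivity of intersections for a generic almost complex structure;
- it pairs nonnegatively with curves of nonnegative square, by the light cone lemma.

Since $\ell^2=0$, every component of a stable curve in class $\ell$ is orthogonal to $\ell$. If a nonconstant component has nonnegative square, its class is a positive multiple of the primitive class $\ell$. By area, it is then the whole curve.

So all other stable curves in class $\ell$ are supported on spheres of negative square and area at most $\omega(\ell)$. For each $n$ there are finitely many such spheres, and they meet $S$ in a finite set.

Choose $\tau_0\in(-1,1)$ so that the circle $\kappa=\{\tau_0\}\times K\subset S$ misses this set. Through each $z\in\kappa$ there is then an embedded sphere $\ell_z$ in class $\ell$. It is unique because $\ell^2=0$, and it varies continuously in the $C^\infty$ topology by Gromov compactness.

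By positivity of intersections, $\ell_z$ meets $S$ only at $z$, and transversally. For the same reason it misses the end chains and the curves $\mathcal F_i$.

**Step 4: good levels contain one circle.** Call $\tau\in(-n/2,n/2)$ **good** for $\ell_z$ if both of the following hold:

- $\ell_z$ is transverse to $\{\tau\}\times S^3$;
- every circle of intersection, oriented as a boundary of the inner part, misses $K$, has linking number at least $2$ with $K$, and is not peripheral.

For large $n$, every $\ell_z$ has good levels in both $(-n/2,-1)$ and $(1,n/2)$. A sequence of counterexamples would contradict (Q7) and $(\ast\ast)$. Fix such an $n$.

Cut $\ell_z$ along a good level. Both sides are nonempty, because $\ell_\pm\neq0$. Since the level is a 3-sphere, each component $P$ has a class $[P]\in\mathbb L_\sigma$, where $\sigma=+$ on the inner side and $\sigma=-$ on the outer side.

The class $[P]$ is orthogonal to the end chains and to the classes $f_i$ lying in $\mathbb L_\sigma$. Those classes, together with $e_\sigma$, form a basis of $\mathbb L_\sigma$. Hence $[P]=k_P\ell_\sigma$ for an integer $k_P$.

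Let $d_P\ge2$ be the total linking number with $K$ of the circles bounding $P$. Cap $P$ with a Seifert surface and use (4). This gives
$$k_P\,\tfrac{p-1}2=d_P-P\cdot S\quad(P\text{ inner}),\qquad k_P\,\tfrac{p+1}2=d_P+P\cdot S\quad(P\text{ outer}).$$
Since $P\cdot S\in\{0,1\}$, every $k_P$ is positive. On each side the $k_P$ sum to $1$, so each side has exactly one component. As $\ell_z$ is a sphere, it meets the good level in exactly one circle.

**Step 5: a commutation relation.** For $z\in\kappa$, choose good levels $\tau'<-1$ and $\tau''>1$. By Step 4, the part of $\ell_z$ between them is an annulus. Removing a small disc around $z$ leaves a pair of pants, which projects to $S^3\setminus K$. The cuff around $z$ is a meridian $\mu$.

Join this cuff to the cuff at level $\tau'$ by an embedded arc. The latter cuff then defines a non-peripheral element $w_z\in\pi_1(S^3\setminus K)$, based on the meridian at $z$.

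Two such arcs differ only by twisting about the cuffs. So $w_z$ is well defined up to conjugation by powers of $\mu$. It does not depend on the good levels chosen, because the part of $\ell_z$ between two good levels on the same side of $z$ is an annulus disjoint from $S$.

A good level for $\ell_z$ remains good when $z$ moves slightly. So $w_z$ is locally constant, up to the same ambiguity, as the base point is transported along the boundary torus. Going once around $\kappa$ gives
$$\lambda\,w_z\,\lambda^{-1}=\mu^j\,w_z\,\mu^{-j}$$
for some $j$, where $\lambda$ is the longitude.

Thus $w_z$ commutes with the nontrivial peripheral element $\mu^{-j}\lambda$. In a hyperbolic knot group, the centralizer of such an element is the peripheral subgroup. So $w_z$ is peripheral, a contradiction. ∎

**Proof of Theorem A.** The case of the unknot is [KMOS]. In the remaining cases, Propositions 5.1 and 6.1 show that $K$ is not hyperbolic. Then $(K,p)$ is a Berge surgery [Mo, BL, Wu]. Homologous Berge surgeries coincide, so $K=B$. ∎

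## 7. Proofs of the corollaries

**Proof of Corollary 1.** There are $\gg N\log N$ coprime pairs $a,b\ge2$ with $ab+1\le N$. So it suffices to show that the types other than I and II in Berge's list [Gr, §1.2] have $O(N)$ entries $(p,k)$ with $p\le N$.

In types VII and VIII, $k$ is a root modulo $p$ of a fixed irreducible quadratic. The number of such roots, summed over $p\le N$, is $O(N)$. The sporadic types contribute $O(\sqrt N)$.

In types III–V we have $p\equiv\pm Ad\pmod{k^2}$, where $A$ and $jd$ lie in $\{k\pm1,2k\pm1\}$ for some integer $j\ge1$. Moreover $Ad=(c/j)k^2+O(k)$, where either $c=1$, or $c=2$ and $j$ is odd.

For $k\le10\sqrt N$, each pair $(k,d)$ gives $O(N/k^2)$ entries. There are $O(\sqrt k)$ choices of $d$, so the total is $O(N)$.

For $k>10\sqrt N$ and $N$ large, there are two cases.

- If $j=1$, then $p\in\{k\pm1,2k\pm1\}$. This gives $O(N)$ entries.
- If $j>1$, then $c/j\le2/3$, which forces $p=Ad\gg jd^2$. There are $O(N)$ such pairs $(j,d)$. ∎

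**Proof of Corollary 2.** The Alexander polynomial distinguishes torus knots up to mirroring, so suppose that $K$ is not a torus knot. By [CGLS] the slope is an integer $p$, and after mirroring it is positive.

Take $a<b$. Greene's bound $2g-1\le p-2\sqrt{(4p+1)/5}$ [Gr, Theorem 1.4] gives $p\ge2g+3=(a-1)(b-1)+3$. Therefore
$$1<a<b<p-1,\qquad ab+1<2p.\tag{5}$$

We compare Reidemeister torsions, as Kadokami does in [Ka]. Let the Heegaard cores of $K_p$ represent $i\mu_K$ and $j\mu_K$. For every $p$-th root of unity $\zeta\ne1$, we have
$$\Delta_K(\zeta)\,(\zeta^i-1)(\zeta^j-1)\doteq(\zeta-1)^2,$$
where $\doteq$ means equality up to sign and a power of $\zeta$. In particular, $\Delta_K(\zeta)$ is a unit of $\mathbb Z[\zeta]$.

If $\zeta$ had prime order dividing $a$, then $\Delta_K(\zeta)$ would be $b$ times a unit. The same holds with $a$ and $b$ exchanged. So $\gcd(p,ab)=1$, and
$$(\zeta^{ab}-1)(\zeta^i-1)(\zeta^j-1)\doteq(\zeta-1)(\zeta^a-1)(\zeta^b-1).$$

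Franz's independence lemma (see [Tu]) gives $\{ab,i,j\}=\{1,a,b\}$ as multisets in $(\mathbb Z/p)^\times/\pm1$. By (5), this forces $p=ab\pm1$ and $\{i,j\}=\{a,b\}$ up to signs.

The cores of $(T_{a,b})_p$ also represent $\pm a$ and $\pm b$ times the meridian. By Lemma 2.1, $(K,p)$ is homologous to $(T_{a,b},p)$. Theorem A gives $K=T_{a,b}$, a contradiction. ∎

**Proof of Corollary 3.** Fiberedness is (Q1), and the upper bound follows from [Ba]. Greene proved the lower bound with two possible exceptions; see [Gr, §1.1] and [SS, §1]. In these, $K$ has the knot Floer homology of $T_{3,5}$ with $p=14$, or of $T_{4,5}$ with $p=19$. The first was excluded in [Guo, SS]. Corollary 2 excludes both. ∎

**Proof of Corollary 4.** An orientation-preserving homeomorphism $K_p\to(T_{a,b})_p$ preserves the linking form. So it takes $\mu_K$ to $k\mu_{T_{a,b}}$ with $k^2\equiv1\pmod p$. For the given $p$, this forces $k\equiv\pm1$. Now apply Theorem A or Theorem B. ∎
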